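\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\let\pa=\partial
\let\eps=\varepsilon
\let\na=\nabla
\newcommand{\R}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Id}{Id}
\newtheorem{defi}{Definition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Non-uniqueness by buoyancy]
{Non-uniqueness by buoyancy for the Navier-Stokes-Fourier system}
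\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a viscous heat-conducting perfect gas in $\R^3$, with constant
coefficients, a potential force and no heat source. We prove that weak solutions
satisfying the balance laws of both energy and entropy need not be unique, even if
the gas is initially at equilibrium. The force is radial, arbitrarily small in
$L^1_tL^2_x$, and smooth outside one point of space-time. The solutions separate
through a convective instability, which we obtain in a low Mach number limit by
isolating the buoyancy from the acoustic part of the equations.
\end{abstract}
\maketitle

\section{Introduction}

The purpose of this work is to show that the balance laws of mass, momentum, energy
and entropy do not determine the motion of a viscous heat-conducting gas in a
potential field. The mechanism is the one that underlies the Oberbeck-Boussinesq
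approximation: hot gas lying below cold gas tends to rise. Around a sufficiently
concentrated hot spot, this happens so fast that convection may start without any
initial disturbance.

\subsection{Formal derivation}
The density $\rho$, velocity $u$ and temperature $\theta$ of a perfect gas in $\R^3$,
subject to a given potential $V=V(t,x)$, obey the Navier-Stokes-Fourier system
\begin{equation}\label{NSF}
\left\{\begin{aligned}
&\pa_t\rho+\dv(\rho u)=0,\\
&\pa_t(\rho u)+\dv(\rho u\otimes u)+\na(\rho\theta)=\dv\bS+\rho\na V,\\
&\pa_t(\rho e)+\dv\bigl((\rho e+\rho\theta)u-\bS u-\kappa\na\theta\bigr)=\rho u\cdot\na V.
\end{aligned}\right.
\end{equation}
Here $e=\frac12|u|^2+c_v\theta$ and $\bS=\bS(u)=\mu(\na u+{}^t\na u)+\lambda\dv u\Id$.
The coefficients are arbitrary constants such that
$$\mu>0,\qquad 3\lambda+2\mu\geq0,\qquad\kappa>0,\qquad c_v>0.$$
We put $\nu:=\lambda+2\mu$, $\gamma:=1+1/c_v$ and $\cA:=\mu\Delta+(\lambda+\mu)\na\dv$.
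For smooth solutions, the entropy $s=c_v\log\theta-\log\rho$ satisfies
\begin{equation}\label{entropy}
\pa_t(\rho s)+\dv(\rho su-\kappa\na\log\theta)
=\sigma:=\frac{\bS:\na u}\theta+\kappa|\na\log\theta|^2\geq0.
\end{equation}
Dilating $t$ and $x$ by the same factor multiplies $\mu$, $\lambda$ and $\kappa$ by a
common constant. We therefore \emph{assume throughout that $\kappa=c_v$}. The
temperature equation is then
\begin{equation}\label{temp}
\rho(\pa_t\theta+u\cdot\na\theta)+c_v^{-1}\rho\theta\dv u-\Delta\theta=c_v^{-1}\bS:\na u.
\end{equation}
The system remains invariant, for all $r>0$, under
\begin{equation}\label{scaling}
(\rho,u,\theta,V)(t,x)\longrightarrow(\rho,r^{-1}u,r^{-2}\theta,r^{-2}V)(t/r^2,x/r).
\end{equation}

Any positive solution $\bar\theta$ of the heat equation provides a state of rest:
\begin{equation}\label{rest}
(\rho,u,\theta)=(1,0,\bar\theta),\qquad V=\bar\theta-1.
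\end{equation}
Let us write $\rho=1+a$ and $\theta=\bar\theta+\vartheta$, and linearize. For the
moment we ignore diffusion and the time dependence of $\bar\theta$. The fluctuations
of pressure $q:=\bar\theta a+\vartheta$ and of entropy
$\beta:=c_v\vartheta/\bar\theta-a$ then satisfy
\begin{equation}\label{formal}
\left\{\begin{aligned}
&\pa_tq+\gamma\bar\theta\dv u+u\cdot\na\bar\theta=0,\\
&\pa_tu+\na q-\frac{q\na\bar\theta}{\gamma\bar\theta}=-\frac{\beta\,\na V}{1+c_v},\\
&\pa_t\beta=-c_v\,u\cdot\na\log\bar\theta.
\end{aligned}\right.
\end{equation}
The spatial operator on the left is the acoustic operator. It is antisymmetric for
the energy $\int|u|^2+q^2/(\gamma\bar\theta)$, so it causes no growth. It vanishes if
$q=0$ and $\dv(\bar\theta^{1/\gamma}u)=0$. On such modes only the buoyancy coupling on
the right is left, as in the Boussinesq system. Since $\na V=\na\bar\theta$, that
coupling contributes $(u\cdot\na\bar\theta)\na\bar\theta/(\gamma\bar\theta)$ to
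$\pa_t^2u$. We thus expect a growth rate of order $|\na\bar\theta|/\bar\theta^{1/2}$.

Now take the self-similar hot spot $\bar\theta=Ae^{t\Delta}|x|^{-2}$ with
$A=\eps^{-2}$ large. Measuring $\theta$ and $V$ in units of $A$ shows that $\eps$ plays
the role of both the Mach and the Froude numbers. At distance $\sqrt t$ from the
origin the growth rate is of order $1/(\eps t)$, while the effects that we ignored act
at the rate $1/t$. Hence there should be perturbations behaving like $t^{c/\eps}$ with
$c>0$, and these vanish at $t=0$.

\subsection{Some related works}
Smooth solutions of \eqref{NSF} with positive density and temperature exist locally in
time and are unique \cite{Nash,VH,MN}. R.~Danchin \cite{D} extended this theory to Besov
spaces that are critical for \eqref{scaling}. In that setting, R.~Danchin and L.~He
\cite{DH} justified the Oberbeck-Boussinesq approximation for small data and potentials.
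Weak solutions of small energy were constructed by D.~Hoff \cite{Hoff} and by X.~Huang
and J.~Li \cite{HL}. For other constitutive laws, E.~Feireisl and A.~Novotn\'y developed
a large data theory based on the balance of energy and the entropy inequality \cite{FN},
and proved weak-strong uniqueness \cite{FN2}. Small forward self-similar solutions of
\eqref{NSF} with $V=0$ were obtained by P.~Germain and T.~Iwabuchi \cite{GI}.

The results on non-uniqueness that are closest to ours are the following.
\begin{itemize}
\item For incompressible flows, H.~Jia and V.~\v Sver\'ak \cite{JS} proposed to deduce
non-uniqueness from the instability of a self-similar solution. With a force, this was
achieved by M.~Vishik \cite{Vi} for the Euler equations, then by D.~Albritton, E.~Bru\'e
and M.~Colombo \cite{ABC} for Leray solutions, the force being in $L^1_tL^2_x$. A
computer-assisted proof without force is given in \cite{HWY}.
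\item For heat-conducting \emph{inviscid} gases, convex integration yields infinitely
many weak solutions \cite{CFK}.
\item For compressible viscous flows, non-uniqueness is proved in \cite{LQZZ} with a
weakened viscosity. Two very recent preprints address the classical viscosity, in
dimension one \cite{P1} and from the state of rest \cite{P2}. As far as we know, these
works concern barotropic fluids.
\end{itemize}
We are not aware of an earlier example of non-uniqueness for \eqref{NSF} among
solutions that obey both laws of thermodynamics, with any kind of force.

\subsection{Aim of the paper}
We give such an example, in which the only external action is a \emph{potential} force.
This restriction matters. The vortices of \cite{ABC,Vi} are maintained by rotational
forces, and a gradient force has no effect at all on the velocity of a homogeneous
incompressible fluid. Another instability is therefore needed. Moreover, as there is no
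heat source, the unstable temperature field has to be produced by the gas itself.

Our starting point is the idea of \cite{DH}. One separates the pressure mode from the
thermal mode, uses the antisymmetry of the acoustic operator to get bounds that are
uniform in the Mach number, and reads the buoyancy on the kernel of that operator. In
\cite{DH} the stratification is weak and this leads to stability. Here it is strong, and
the same splitting leads to an eigenvalue of size $1/\eps$. The dispersive estimates of
\cite{DH} are replaced by a compactness argument.

We also borrow from \cite{JS,Vi,ABC} the passage from self-similar instability to
non-uniqueness, and from \cite{Vi,ABC} the use of a large amplitude to make the
remaining terms perturbative. The instability of \eqref{formal} is an instance of
Schwarzschild's criterion, whose variational proof is classical \cite{Le}. The nonlinear
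argument is a bootstrap in the manner of Y.~Guo and W.~Strauss \cite{GS}.

The results are stated in Section \ref{s:results}. Section \ref{s:hot} treats a gas
with an initial hot spot, and Section \ref{s:eq} shows how to create the hot spot from
equilibrium. Three auxiliary statements are gathered in the Appendix.

\section{Results}\label{s:results}

We denote by $B_r$ the ball of radius $r$ centered at the origin, and set
$\hat x:=x/|x|$. Constants $C$ depend only on the physical coefficients. Constants $K$
may also depend on the other parameters that have been fixed. The energy relative to
the equilibrium $(1,0,1)$ is
$$E:=\int_{\R^3}\Bigl(\frac12\rho|u|^2+c_v\rho(\theta-1-\log\theta)+\rho\log\rho-\rho+1\Bigr)dx.$$

\begin{defi}\label{d:sol}
Let $I=[t_0,t_1]$ and $\na V\in L^1(I;L^2)$. We call $(\rho,u,\theta)$ a \emph{finite
energy solution} on $I$ if:
\begin{enumerate}
\item $\rho$, $1/\rho$ and $1/\theta$ are positive and bounded, $\na u$ and
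$\na\log\theta$ are in $L^2(I;L^2)$, and $\na\theta\in L^1(I;L^2)$;
\item $\rho$, $\rho u$, $\rho e$ and $\rho s$ are in $C(I;L^1_{loc})$, and \eqref{NSF},
\eqref{entropy} hold in the sense of distributions, with locally integrable fluxes and
sources;
\item for all $t\in I$, $E(t)$ is finite and
\begin{equation}\label{energy}
E(t)+\int_{t_0}^t\!\int_{\R^3}\sigma=E(t_0)+\int_{t_0}^t\!\int_{\R^3}\rho u\cdot\na V.
\end{equation}
\end{enumerate}
\end{defi}

The usual notions of weak solution only require inequalities in \eqref{entropy} and
\eqref{energy}, so our counterexamples apply to them as well. The first one starts from
a gas at rest with a hot spot.

\begin{thm}\label{t:hot}
For any integer $k\geq4$ there exists $A_k>0$ with the following property. Let
\begin{equation}\label{data}
\theta_0=1+A|x|^{-2}+h_0\quad\hbox{with}\quad A\geq A_k,\quad h_0\in L^2(\R^3),\quad\inf\theta_0>0,
\end{equation}
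and set $\bar\theta:=e^{t\Delta}\theta_0$, $V:=\bar\theta-1$. Then there exist $T>0$ and
pairwise distinct finite energy solutions
$(\rho_\ell,u_\ell,\theta_\ell)_{\ell\in[0,1]}$ on $[0,T]$ with potential $V$ and
initial data $(1,0,\theta_0)$. They are classical for $t>0$, the one with $\ell=0$ is
\eqref{rest}, and
\begin{equation}\label{close}
\|(\rho_\ell-1,u_\ell,\theta_\ell-\bar\theta)(t)\|_{H^k}\leq Kt\quad\hbox{for }0<t\leq T.
\end{equation}
\end{thm}

Our main result removes the singularity from the data.

\begin{thm}\label{t:eq}
For any $\delta>0$ there exist $0<t_*<T$ and a radial potential $V$, smooth on
$([0,T]\times\R^3)\setminus\{(t_*,0)\}$, with
$$\|\na V\|_{L^1(0,T;L^2)}\leq\delta,$$
for which \eqref{NSF} has a continuum of finite energy solutions on $[0,T]$ with initial
data $(1,0,1)$. These solutions coincide up to time $t_*$, are classical for
$t\neq t_*$, and satisfy $|\rho-1|\leq\delta$.
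\end{thm}

Let us make a few comments.
\begin{enumerate}
\item The force is in the same class $L^1_tL^2_x$ as in \cite{ABC}. No smallness or
largeness is required of $\mu$, $\lambda$, $\kappa$ or $c_v$, and neither vacuum nor
concentration of mass is involved.
\item In Theorem \ref{t:hot}, the density and the velocity are as regular as we wish up
to $t=0$.
\item The choice $\theta_0=1+A|x|^{-2}1_{B_r}$ is allowed, and its energy tends to $0$
with $r$. In that case $\theta_0-1\in\dot B^{-1/2}_{2,\infty}$ and
$\|\na V(t)\|_{\dot B^{1/2}_{2,1}}\leq K/t$. The critical conditions
$\theta_0-1\in\dot B^{-1/2}_{2,1}$ and $\na V\in L^1_t(\dot B^{1/2}_{2,1})$ of \cite{D}
are thus missed only by a logarithm.
\item The potential depends on time and is unbounded. We do not settle the case $V=0$,
nor that of the constitutive laws of \cite{FN}.
\end{enumerate}

The proof has three stages. We first show that, in similarity variables, the
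linearization about the hot spot has a leading eigenvalue whose real part is at least of
order $\sqrt A$. Next we prove that high Sobolev norms are controlled by the $L^2$ norm,
up to a growth rate independent of $A$. This compensates for the loss of derivatives in
the nonlinear terms and gives Theorem \ref{t:hot}. Finally, we produce data of the form
\eqref{data} by viscous heating, using small and fast radial oscillations.

\section{Instability and non-uniqueness for a hot spot}\label{s:hot}

Let $\theta_0$ satisfy \eqref{data}. We set $\tau:=\log t$, $\xi:=x/\sqrt t$ and
\begin{equation}\label{change}
\rho=1+a(\tau,\xi),\qquad u=t^{-1/2}w(\tau,\xi),\qquad
\theta=\bar\theta+t^{-1}\eta(\tau,\xi).
\end{equation}
We have $t\bar\theta=\bar\Theta:=A\Theta(\xi)+G(\tau,\xi)$, where
$G:=t(1+e^{t\Delta}h_0)(\sqrt t\,\xi)$ and
$$\Theta(\xi):=e^{\Delta}|\xi|^{-2}=\frac14\int_0^1e^{-p|\xi|^2/4}\frac{dp}{\sqrt{1-p}}\cdotp$$
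The last formula follows from $|\xi|^{-2}=\int_0^\infty e^{-p|\xi|^2}dp$. It shows that
$\Theta$ is smooth and radial, that $\na\Theta\neq0$ away from the origin, and that
\begin{equation}\label{Theta}
\Theta\approx(1+|\xi|)^{-2},\qquad|\na^j\Theta|\leq C_j(1+|\xi|)^{-2-j}.
\end{equation}
Since $h_0\in L^2$, the smoothing properties of the heat flow give, for every $j$,
\begin{equation}\label{G}
\|G(\tau)\|_{W^{j,\infty}}\leq K_je^{\tau/4}\quad\hbox{for }\tau\leq0.
\end{equation}
With $V=\bar\theta-1$, the system for $\Phi:=(a,w,\eta)$ is
\begin{equation}\label{ss}
\pa_\tau\Phi=\cL\Phi+\cG\Phi+\cN,
\end{equation}
where, denoting $D_j:=\frac12(j+\xi\cdot\na)$,
$$\cL\Phi:=\begin{pmatrix}D_0a-\dv w\\ D_1w+\cA w-A\Theta\na a-\na\eta\\
D_2\eta+\Delta\eta-A(w\cdot\na\Theta+c_v^{-1}\Theta\dv w+a\Delta\Theta)\end{pmatrix},$$
$\cG\Phi:=-(0,\,G\na a,\,w\cdot\na G+c_v^{-1}G\dv w+a\Delta G)$, and $\cN$ has components
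\begin{align*}
\cN_1&:=-\dv(aw),\qquad
\cN_2:=-w\cdot\na w-\frac{a\cA w+(\eta-a\bar\Theta)\na a}{1+a},\\
\cN_3&:=-w\cdot\na\eta-c_v^{-1}\eta\dv w
+\frac{a^2\Delta\bar\Theta-a\Delta\eta+c_v^{-1}\bS(w):\na w}{1+a}\cdotp
\end{align*}

\subsection{The linearized system}
Functions are complex valued in this subsection and the next one. Let $m:=1+A\Theta$.
By \eqref{Theta},
\begin{equation}\label{m}
m\geq1\quad\hbox{and}\quad(1+|\xi|)|\na m|+|\Delta m|\leq Cm,\quad\hbox{uniformly in }A.
\end{equation}
We endow $\cH:=L^2(\R^3)^5$ with the inner product $\langle\cdot,\cdot\rangle_A$ of the
equivalent norm
$$\|\Phi\|_A^2:=\int\Bigl(m|a|^2+|w|^2+\frac{c_v}m|\eta|^2\Bigr)d\xi.$$
The thermal mode, on which the pressure $ma+\eta$ vanishes, is spanned by $(1,0,-m)$.
We single out the buoyancy by setting
$$\cB\Phi:=\frac{w\cdot\na m}m\,(1,0,-m)\quad\hbox{and}\quad\cM:=\cL-\cB.$$

In the variables $(t,x)$, the equations $\pa_\tau\Phi=\cL\Phi$ and
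$\pa_\tau\Phi=\cM\Phi$ have smooth bounded coefficients, locally uniformly in $t>0$.
The associated forms are continuous on $L^2\times H^1\times H^1$ and satisfy G\aa rding's
inequality on that space. By J.-L.~Lions' theorem, each datum in $\cH$ gives rise to a
unique solution that is continuous in $\cH$, with $(w,\eta)\in L^2_{loc}(H^1)$. This
defines two strongly continuous semigroups on $\cH$, which commute with rotations and
with complex conjugation. Their generators, still denoted by $\cL$ and $\cM$, differ by
the bounded operator $\cB$.

\subsubsection*{Step 1: An energy estimate uniform in the Mach number}
Let $\Phi$ be a solution of $\pa_\tau\Phi=\cL\Phi+\cF$ in the above class, with
$\cF\in L^2_{loc}(L^2\times H^{-1}\times H^{-1})$. We claim that
\begin{equation}\label{basic}
\frac12\frac d{d\tau}\|\Phi\|_A^2+\frac\mu2\|\na w\|_{L^2}^2
+\frac{c_v}2\|m^{-\frac12}\na\eta\|_{L^2}^2
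\leq C_0\|\Phi\|_A^2+\re\langle\cB\Phi+\cF,\Phi\rangle_A,
\end{equation}
with $C_0>0$ \emph{independent of $A$}. The integrations by parts below are justified by
performing them in the variables $(t,x)$.

For each of the weights $p=m$, $1$, $c_v/m$, we have by \eqref{m}
$$\re\int p\,\bar\varphi\,D_j\varphi
=\frac14\int\bigl((2j-3)p-\xi\cdot\na p\bigr)|\varphi|^2\leq C\int p|\varphi|^2.$$
As $\lambda+\mu\geq0$, the viscous term contributes at most $-\mu\|\na w\|^2_{L^2}$.
Using \eqref{m} again,
$$\re\int\frac{c_v}m\bar\eta\,(\Delta\eta-a\Delta m)
\leq-\frac{c_v}2\|m^{-\frac12}\na\eta\|_{L^2}^2+C\|\Phi\|_A^2.$$
Since $A\Theta=m-1$, the remaining terms are
\begin{multline*}
-\re\int\Bigl(m\bar a\dv w+\bar w\cdot\bigl((m-1)\na a+\na\eta\bigr)
+\frac{\bar\eta}m\bigl(c_vw\cdot\na m+(m-1)\dv w\bigr)\Bigr)\\
=\re\int\Bigl(\frac{\bar\eta}m-\bar a\Bigr)\dv w
+\re\int\Bigl(\bar a-\frac{c_v\bar\eta}m\Bigr)w\cdot\na m.
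\end{multline*}
The large acoustic terms have cancelled. Because $m\geq1$, the first term on the right
is at most $\frac\mu2\|\na w\|_{L^2}^2+C\|\Phi\|_A^2$. The second one equals
$\re\langle\cB\Phi,\Phi\rangle_A$. This proves \eqref{basic}.

Taking $\cF=-\cB\Phi$, we obtain the following bounds in operator norm:
\begin{equation}\label{M}
\|e^{\tau\cM}\|_A\leq e^{C_0\tau},\qquad
\|(z-\cM)^{-1}\|_A\leq(\re z-C_0)^{-1}\quad\hbox{if }\re z>C_0.
\end{equation}

\subsubsection*{Step 2: Compactness of the buoyancy term}
Fix $A$ and $\tau>0$, and let $\Phi_j\rightharpoonup0$ in $\cH$. The velocity component
of $e^{\tau'\cM}\Phi_j$ tends weakly to $0$ in $L^2(0,\tau;H^1)$, and its time derivative
is bounded in $L^2(0,\tau;H^{-1}_{loc})$. By the Aubin-Lions lemma, it tends to $0$ in
$L^2(0,\tau;L^2_{loc})$. As $\na m$ vanishes at infinity, $\cB e^{\tau'\cM}\Phi_j\to0$ in
$L^2(0,\tau;\cH)$. Consequently,
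\begin{equation}\label{compact}
e^{\tau\cL}-e^{\tau\cM}=\int_0^\tau e^{(\tau-\tau')\cL}\cB e^{\tau'\cM}\,d\tau'
\quad\hbox{is compact on }\cH.
\end{equation}

\subsection{The low Mach number limit}
Let $\omega(A):=\lim_{\tau\to\infty}\tau^{-1}\log\|e^{\tau\cL}\|_A$ be the growth bound of
the linearized flow.

\begin{prop}\label{p:growth}
There exists $\zeta_0>0$ such that $\omega(A)\geq\frac12\zeta_0\sqrt A$ for all large
enough $A$.
\end{prop}

The proof takes four steps.

\subsubsection*{Step 1: Reduction to a scalar equation}
Put $\eps:=A^{-1/2}$, $\Theta_\eps:=\Theta+\eps^2=\eps^2m$ and
$$n_\eps:=\Theta_\eps^{-1/2}\na\Theta,\qquad n:=\Theta^{-1/2}\na\Theta.$$
The radial field $n$ vanishes at the origin and at infinity, $|n_\eps|\leq|n|$, and
$n_\eps\to n$ uniformly. We factorize $\eps\cB=J_\eps P_\eps$, where
$$P_\eps\Phi:=n_\eps\cdot w,\qquad J_\eps f:=(m^{-1/2}f,0,-m^{1/2}f),\qquad
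\|J_\eps f\|_A^2=(1+c_v)\|f\|_{L^2}^2.$$
For $\re\zeta>C_0\eps$ we define the analytic family of operators on $L^2(\R^3)$
$$T_\eps(\zeta):=P_\eps(\zeta-\eps\cM)^{-1}J_\eps.$$
Let $Y\subset L^2(\R^3)$ be the space of functions $\sum_{i=1}^3f_i(|\xi|)\hat\xi_i$, that
is, of spherical harmonic degree one. The orthogonal projector onto $Y$ is a weighted
average of rotations. Hence any bounded operator commuting with rotations preserves $Y$.
From now on we let $T_\eps(\zeta)$ act on $Y$.

If $\zeta-\eps\cL$ is invertible, the resolvent identity shows that
$\Id+P_\eps(\zeta-\eps\cL)^{-1}J_\eps$ is the inverse of $\Id-T_\eps(\zeta)$. Therefore
\begin{equation}\label{BS}
\Id-T_\eps(\zeta)\hbox{ not invertible on }Y\quad\Longrightarrow\quad
\omega(A)\geq\eps^{-1}\re\zeta.
\end{equation}

\subsubsection*{Step 2: The limit operator}
We introduce
$$\cD w:=(\gamma\Theta)^{-1/2}(\gamma\Theta\dv w+w\cdot\na\Theta),\qquad
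X:=\{w\in L^2:\cD w\in L^2\}.$$
As $\Theta$ is bounded, truncation and mollification show that $C_c^\infty$ is dense in
$X$. Let $H\geq0$ be the self-adjoint operator associated with the closed form
$$\mathfrak h(w):=\|\cD w\|_{L^2}^2+(1+c_v)^{-1}\|n\cdot w\|_{L^2}^2,\qquad w\in X.$$
For $\re\zeta>0$ and $f\in Y$ we set $T_0(\zeta)f:=n\cdot(\zeta^2+H)^{-1}(nf)$. This is an
analytic family of operators on $Y$. For real $\zeta$ they are self-adjoint and
nonnegative, and their norm tends to $0$ as $\zeta\to+\infty$.

To bound them from below, we use the kernel of the acoustic operator. Choose a nonzero
real $\varphi\in C_c^\infty(0,\infty)$, let $e_3:=(0,0,1)$, and set
$$w_*:=\Theta^{-1/\gamma}\curl\bigl(\varphi(|\xi|)\,e_3\times\xi\bigr).$$
Then $\dv(\Theta^{1/\gamma}w_*)=0$, which means that $\cD w_*=0$. Moreover
$\xi\cdot w_*=2\Theta^{-1/\gamma}\varphi\,\xi_3$, so $f_*:=n\cdot w_*$ is a nonzero element
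of $Y$. For $\zeta>0$, the Cauchy-Schwarz inequality gives
$$\|f_*\|_{L^2}^4=|(nf_*|w_*)_{L^2}|^2\leq(T_0(\zeta)f_*|f_*)_{L^2}
\bigl(\zeta^2\|w_*\|_{L^2}^2+(1+c_v)^{-1}\|f_*\|_{L^2}^2\bigr).$$
Hence $\liminf_{\zeta\to0^+}\|T_0(\zeta)\|\geq1+c_v>1$. By continuity,
\begin{equation}\label{zeta0}
\|T_0(\zeta_0)\|=1\quad\hbox{for some }\zeta_0>0.
\end{equation}

\subsubsection*{Step 3: Convergence}
We claim that, along any sequence $\eps\to0$,
\begin{equation}\label{ws}
\zeta_\eps\to\zeta,\ \ \re\zeta>0,\ \ f_\eps\rightharpoonup f\hbox{ in }Y
\quad\Longrightarrow\quad
F_\eps:=T_\eps(\zeta_\eps)f_\eps\to T_0(\zeta)f\hbox{ strongly}.
\end{equation}
Write $(\zeta_\eps-\eps\cM)^{-1}J_\eps f_\eps=(\eps a_\eps,w_\eps,\eps^{-1}\eta_\eps)$, so
that $F_\eps=n_\eps\cdot w_\eps$. By \eqref{M}, the functions $\Theta_\eps^{1/2}a_\eps$,
$w_\eps$ and $\Theta_\eps^{-1/2}\eta_\eps$ are bounded in $L^2$. In the sense of
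distributions,
\begin{equation}\label{res}
\left\{\begin{aligned}
&(\zeta_\eps-\eps D_0)a_\eps+\dv w_\eps=\Theta_\eps^{-1/2}(f_\eps-F_\eps),\\
&(\zeta_\eps-\eps D_1-\eps\cA)w_\eps+\Theta\na a_\eps+\na\eta_\eps=0,\\
&(\zeta_\eps-\eps D_2-\eps\Delta)\eta_\eps+w_\eps\cdot\na\Theta
+c_v^{-1}\Theta\dv w_\eps+\eps a_\eps\Delta\Theta=-\Theta_\eps^{1/2}(f_\eps-F_\eps).
\end{aligned}\right.
\end{equation}
Let $(a,w,\eta)$ be a weak limit point in $L^2_{loc}$. It solves \eqref{res} with
$\eps=0$ and $F=n\cdot w$. Setting $q:=\Theta a+\eta$, we know that $w$ and
$\Theta^{-1/2}q$ are in $L^2$. Adding $\Theta$ times the first equation to the third one
gives $\zeta q=-(\gamma\Theta)^{1/2}\cD w$. In particular $w\in X$. The first two
equations then become
$$\zeta a=\frac{\zeta q}{\gamma\Theta}+\Theta^{-1/2}\Bigl(f-\frac{n\cdot w}{1+c_v}\Bigr),
\qquad\zeta w+\na q=a\na\Theta.$$
Eliminating $a$ and $q$, we get
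$$\zeta^2w+\cD^*\cD w+(1+c_v)^{-1}(n\cdot w)n=nf.$$
Since $C_c^\infty$ is dense in $X$, this means that $w=(\zeta^2+H)^{-1}(nf)$. Thus
$F_\eps\rightharpoonup T_0(\zeta)f$.

Strong convergence comes from the mass equation. The field
$v_\eps:=w_\eps-\frac\eps2\xi a_\eps$ satisfies
$$\dv v_\eps=\Theta_\eps^{-1/2}(f_\eps-F_\eps)-(\zeta_\eps+\tfrac32\eps)a_\eps,$$
so $v_\eps$ and $\dv v_\eps$ are bounded in $L^2_{loc}$. Denote by $[g](r)$ the mean of $g$
over the sphere $|\xi|=r$. By the divergence theorem,
$$r^{-2}\pa_r\bigl(r^2[\hat\xi_i\,\hat\xi\cdot v_\eps]\bigr)
=[\hat\xi_i\dv v_\eps+v_\eps\cdot\na\hat\xi_i].$$
Hence $[\hat\xi_i\,\hat\xi\cdot v_\eps]$ is bounded in $H^1_{loc}(0,\infty)$. As
$v_\eps-w_\eps\to0$ in $L^2_{loc}$ and $n_\eps$ is radial, $[\hat\xi_iF_\eps]$ is relatively
compact in $L^2_{loc}(0,\infty)$. Now $F_\eps=3\sum_i[\hat\xi_iF_\eps]\hat\xi_i$, because
$F_\eps\in Y$. So $F_\eps$ converges strongly on every shell $\{1/r\leq|\xi|\leq r\}$.
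Outside the shell, its $L^2$ norm is uniformly small for large $r$, since
$|F_\eps|\leq|n||w_\eps|$ and $n$ vanishes at the origin and at infinity. This proves
\eqref{ws}.

\subsubsection*{Step 4: Persistence of the unstable mode}
Let $f_j\rightharpoonup0$ in $Y$. Applying \eqref{ws} to constant sequences, we find
$\eps_j\to0$ such that $(T_{\eps_j}(\zeta)-T_0(\zeta))f_j\to0$. A second use of \eqref{ws}
gives $T_0(\zeta)f_j\to0$. So $T_0(\zeta)$ is compact. It follows that $T_\eps\to T_0$ in
operator norm, locally uniformly in $\{\re\zeta>0\}$. Indeed, for sequences as in
\eqref{ws}, $T_\eps(\zeta_\eps)f_\eps$ and $T_0(\zeta_\eps)f_\eps$ have the same strong limit.

By \eqref{zeta0} and compactness, $1$ is an eigenvalue of $T_0(\zeta_0)$. By the analytic
Fredholm theorem, $\Id-T_0(\zeta)$ is invertible on some circle
$|\zeta-\zeta_0|=r<\zeta_0/2$. Suppose that $\Id-T_\eps(\zeta)$ is invertible on the whole
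closed disc, for a sequence $\eps\to0$. The inverses are uniformly bounded on the
circle, hence also at $\zeta_0$ by the maximum principle. In the limit,
$\Id-T_0(\zeta_0)$ would be injective, which is false. Proposition \ref{p:growth} now
follows from \eqref{BS}.\qed

\subsection{A priori estimates for the nonlinear system}
Fix $k\geq4$ and $A$, and set $E_k:=\sum_{|\alpha|\leq k}\|\pa^\alpha\Phi\|_A^2$, which is
equivalent to $\|\Phi\|_{H^k}^2$. The point of the next statement is that the rate
$\Lambda_k:=C_0+k/2+1$ does not depend on $A$.

\begin{prop}\label{p:high}
There exist $\delta_0>0$, $\tau_0\leq0$ and $K$ such that any real solution of \eqref{ss}
with the regularity of Proposition \ref{p:local} satisfies
$$\frac d{d\tau}E_k\leq2\Lambda_kE_k+K\|\Phi\|_{L^2}^2
\quad\hbox{as long as }\tau\leq\tau_0\hbox{ and }\|\Phi\|_{H^k}\leq\delta_0.$$
\end{prop}
\begin{proof}
We take $\delta_0$ small enough to ensure $|a|\leq1/2$, and put
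$W:=\|\na(w,\eta)\|_{H^k}$. Let us apply \eqref{basic} to $\pa^\alpha\Phi$ for
$|\alpha|\leq k$.

We have $\pa^\alpha D_j=(D_j+|\alpha|/2)\pa^\alpha$. The other commutators with $\cL$ occur
only in the equations for $w$ and $\eta$, and their $L^2$ norm is at most
$K\|\Phi\|_{H^k}$. Together with the buoyancy term, they contribute at most
$K\|\Phi\|_{H^k}\|(w,\eta)\|_{H^k}$.

Since $H^{k-1}$ is an algebra, \eqref{G} gives
$$\|\cG\Phi\|_{H^{k-1}}+\|(\cN_2,\cN_3)\|_{H^{k-1}}
\leq K(e^{\tau/4}+\|\Phi\|_{H^k})(\|\Phi\|_{H^k}+W).$$
These terms are paired with derivatives of $w$ and $\eta$ only, so we may integrate by
parts once when $\alpha\neq0$.

Finally, $\pa^\alpha\cN_1+w\cdot\na\pa^\alpha a$ is bounded in $L^2$ by
$K\|w\|_{H^{k+1}}\|a\|_{H^k}$. The convection term is handled, after the usual
mollification, by the identity
$$-\int m\,\pa^\alpha a\;w\cdot\na\pa^\alpha a=\frac12\int\dv(mw)\,|\pa^\alpha a|^2.$$
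Summing over $\alpha$, we arrive at
\begin{multline*}
\frac12\frac d{d\tau}E_k+K^{-1}W^2\leq\Bigl(C_0+\frac k2\Bigr)E_k
+K\|\Phi\|_{H^k}\|(w,\eta)\|_{H^k}\\
+K(e^{\tau/4}+\|\Phi\|_{H^k})(\|\Phi\|_{H^k}+W)^2.
\end{multline*}
The last term is at most $\frac12E_k+\frac12K^{-1}W^2$ if $\delta_0$ and $e^{\tau_0}$ are
small. The previous one is at most $\frac12E_k+K'\|(w,\eta)\|_{H^k}^2$. By interpolation,
$K'\|(w,\eta)\|_{H^k}^2\leq\frac12K^{-1}W^2+K''\|\Phi\|_{L^2}^2$, and the result follows.
\end{proof}

\subsection{The proof of non-uniqueness}
We now prove Theorem \ref{t:hot}. Proposition \ref{p:growth} allows us to choose $A_k$ so
that $\omega:=\omega(A)>\Lambda_k+1$ for all $A\geq A_k$. By \eqref{M} and
\eqref{compact}, Proposition \ref{p:semigroup} applies to $\cL$. It provides an
eigenvalue $z_0$ with $\re z_0=\omega$, an eigenfunction $\Phi_0$, and a projector $\Pi$ of
finite rank. Multiplying $\Phi_0$ by $i$ if necessary, we assume that $\re\Phi_0\neq0$.

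The space $\Pi(C_c^\infty)$ is dense in the range of $\Pi$, hence equal to it. So there is
$\Psi\in C_c^\infty$ with $\Pi\Psi=\Phi_0$. For some $\omega'<\omega$,
\begin{equation}\label{lin}
\|e^{\tau\cL}\Psi-e^{z_0\tau}\Phi_0\|_{L^2}\leq Ke^{\omega'\tau}\quad\hbox{and}\quad
\|e^{\tau\cL}\|_{L^2\to L^2}\leq Ke^{(\omega+1/8)\tau}\quad\hbox{for }\tau\geq0.
\end{equation}

Fix $\ell\in[0,1]$. For a large integer $j$, let $\Phi^j$ be the solution of \eqref{ss}
given by Proposition \ref{p:local}, with
$$\Phi^j(-j)=\ell\re(e^{-z_0j}\Psi).$$
Let $\Phi^j_L(\tau):=e^{(\tau+j)\cL}\Phi^j(-j)$. By \eqref{lin}, there is $K_1$ independent
of $j$ and $\ell$ such that $\|\Phi_L^j(\tau)\|_{L^2}\leq K_1e^{\omega\tau}$. Moreover,
$\Phi^j_L(\tau)\to\ell\re(e^{z_0\tau}\Phi_0)$ in $L^2$ as $j\to\infty$, for each $\tau$.

Let $\tau_1\leq\tau_0$, to be chosen below. Consider the largest subinterval of
$[-j,\tau_1]$ starting at $-j$ on which $\Phi^j$ exists and
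\begin{equation}\label{boot}
\|\Phi^j(\tau)\|_{L^2}\leq2K_1e^{\omega\tau},\qquad\|\Phi^j(\tau)\|_{H^k}\leq\delta_0.
\end{equation}
As $\omega>\Lambda_k$, Proposition \ref{p:high} and Gronwall's lemma give on that interval
\begin{equation}\label{Hk}
\|\Phi^j(\tau)\|_{H^k}\leq Ke^{\omega\tau}.
\end{equation}
Hence $\|\cG\Phi^j+\cN\|_{L^2}\leq K(e^{\tau/4}+e^{\omega\tau})e^{\omega\tau}
\leq Ke^{(\omega+1/4)\tau}$. Duhamel's formula and \eqref{lin} yield
\begin{equation}\label{error}
\|(\Phi^j-\Phi^j_L)(\tau)\|_{L^2}
\leq K\int_{-j}^\tau e^{(\omega+1/8)(\tau-\tau')}e^{(\omega+1/4)\tau'}d\tau'
\leq Ke^{(\omega+1/4)\tau}.
\end{equation}
The constants are independent of $j$, $\ell$ and $\tau_1$. If $\tau_1$ is sufficiently
negative, \eqref{Hk} and \eqref{error} strictly improve \eqref{boot}. Since
$\bar\theta\geq\inf\theta_0$ and $\omega>1$, they also ensure that $\rho\geq1/2$ and
$\theta\geq\frac12\inf\theta_0$. Therefore $\Phi^j$ exists on the whole of $[-j,\tau_1]$ and
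satisfies \eqref{Hk} and \eqref{error} there.

Let $T:=e^{\tau_1}$. In the variables $(t,x)$, the perturbations are bounded in $H^k$ and
their time derivatives in $H^{k-2}$, uniformly on compact subsets of $(0,T]$. By Ascoli's
theorem, a subsequence converges in $C_{loc}((0,T];H^{k-1/4}_{loc})$. As $k\geq4$, the
limit is a classical solution. The corresponding function $\Phi_\ell$ satisfies
\eqref{Hk} and
$$\|\Phi_\ell(\tau)-\ell\re(e^{z_0\tau}\Phi_0)\|_{L^2}\leq Ke^{(\omega+1/4)\tau}
\quad\hbox{for all }\tau\leq\tau_1.$$
Let $\tau\to-\infty$ along a sequence on which $e^{z_0\tau}=e^{\omega\tau}$. Then
$e^{-\omega\tau}\Phi_\ell(\tau)\to\ell\re\Phi_0$, so different values of $\ell$ give
different solutions. For $\ell=0$, all the functions $\Phi^j$ vanish.

By \eqref{change} and \eqref{Hk}, the left-hand side of \eqref{close} is at most
$Kt^{\omega-k/2-1/4}\leq Kt$. Furthermore $\|\na\bar\theta(t)\|_{L^2}\leq Kt^{-3/4}$. As
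$e^{t\Delta}|x|^{-2}\leq C|x|^{-2}$ and $h_0\in L^2$, we have $\bar\theta(t)-\theta_0\to0$ in
$L^1(B_1)$ and in $L^2(\R^3\setminus B_1)$. Lemma \ref{l:glue} now shows that we have
constructed finite energy solutions on $[0,T]$. Theorem \ref{t:hot} is proved.\qed

\section{The case of a gas initially at equilibrium}\label{s:eq}

We place the singular time at $t=0$ and construct, for $t<0$, a radial solution that ends
with data of the form \eqref{data}. A radial vector field is a gradient, so the momentum
equation will merely define $V$. We have to solve the mass equation and \eqref{temp}.

\subsection{The density and the velocity}
Fix a nonzero real $\varphi\in C_c^\infty(1,2)$, and a smooth $\chi:\R\to[0,1]$ with
$\chi=0$ on $(-\infty,-2]$ and $\chi=1$ on $[-1,\infty)$. For large $N$, we put
$y:=x/\sqrt{|t|}$ and
$$b(r):=N^{-5}\varphi(r)\sin(N^3r),\qquad\Xi(t,x):=\chi(t)\sqrt{|t|}\,b(|y|)\,\hat y.$$
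The mass equation is satisfied if we define, for $t<0$,
$$\rho:=1+\dv\Xi,\qquad\rho u:=-\pa_t\Xi.$$
We have $\rho=1+O(N^{-2})$, and $(\rho-1,u)$ vanishes outside
$$\cK:=\{(t,x):-2\leq t<0,\ |x|\leq2\sqrt{|t|}\}.$$
For $-1\leq t<0$, $\rho=R(y)$ and $u=|t|^{-1/2}U(y)$ where, with $r=|y|$,
$$R=1+b'+\frac{2b}r,\qquad U=\upsilon(r)\hat y,\qquad\upsilon:=\frac{b-rb'}{2R}\cdotp$$
Thus, uniformly in $y$,
\begin{equation}\label{small}
|R-1|+|U|=O(N^{-2}),\qquad U\cdot\na R=O(N^{-1}).
\end{equation}
In contrast, the viscous heating is large. Indeed
$\upsilon'=\frac12Nr\varphi(r)\sin(N^3r)+O(N^{-1})$ and
$\bS(U):\na U=\nu(\upsilon')^2+O(N^{-1})$. Hence, as $N\to\infty$,
\begin{equation}\label{heating}
N^{-2}\,\bS(U):\na U\rightharpoonup\frac\nu8\,r^2\varphi(r)^2\quad\hbox{in }L^2(\R^3).
\end{equation}

\subsection{A self-similar temperature}
For $-1\leq t<0$, the function $\theta_s:=|t|^{-1}\Gamma(y)$ solves \eqref{temp} if and
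only if
\begin{equation}\label{Gamma}
R\bigl(\Gamma+\tfrac12y\cdot\na\Gamma+U\cdot\na\Gamma\bigr)+c_v^{-1}R\Gamma\dv U-\Delta\Gamma
=c_v^{-1}\bS(U):\na U.
\end{equation}

\begin{lem}\label{l:Gamma}
For large $N$, \eqref{Gamma} has a smooth positive radial solution such that
$|y|^2\Gamma\to A(N)$ and $\na\Gamma=O(|y|^{-3})$ at infinity. Moreover
$A(N)\to+\infty$ as $N\to\infty$.
\end{lem}
\begin{proof}
We work in $H^1(e^{-|y|^2/4}dy)$, whose inner product is the bilinear form of
$1+\frac12y\cdot\na-\Delta$. Write $R\dv U=\dv(RU)-U\cdot\na R$ and integrate the first
term by parts. By \eqref{small}, the form of the left-hand side of \eqref{Gamma} differs
from the inner product by a form of norm $O(N^{-1})$. The Lax-Milgram theorem gives a
unique solution, which is radial and smooth. The source being nonnegative, testing with
the negative part of $\Gamma$ gives $\Gamma\geq0$. The strong maximum principle then
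gives $\Gamma>0$.

For $r\geq2$, the function $\psi:=r\Gamma$ satisfies $(\psi'-r\psi/2)'=0$. The solution
$\Gamma=r^{-1}e^{r^2/4}$ is not in the weighted space. So there is a constant $A(N)$ such
that
$$\Gamma=A(N)\,\frac{e^{r^2/4}}{2r}\int_r^\infty e^{-p^2/4}\,dp\quad\hbox{for }r\geq2,$$
which gives the behavior at infinity. By \eqref{heating}, $N^{-2}\Gamma$ converges weakly
to the solution of $(1+\frac12y\cdot\na-\Delta)\Gamma_\infty=\nu r^2\varphi^2/(8c_v)$. As
above, $\Gamma_\infty$ is positive. Hence $N^{-2}A(N)$ has a positive limit.
\end{proof}

\subsection{The proof of Theorem \ref{t:eq}}
We fix $N$ so large that $A:=A(N)\geq A_4$ and $|\rho-1|\leq\min(\delta,1/2)$, and that
the absorption in Step 1 below is possible. For the time being, the equilibrium
temperature is a parameter $\theta_\infty\in(0,1]$. Let $\theta$ solve the \emph{linear}
parabolic equation \eqref{temp} for $t<0$, with $\theta=\theta_\infty$ for $t\leq-2$. It is
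radial, and $\theta-\theta_\infty$ is smooth in time with values in every $H^j$. By the
maximum principle, $\theta$ is bounded away from zero on $(-\infty,t']\times\R^3$ for
each $t'<0$.

\subsubsection*{Step 1: The trace at $t=0$}
On $[-1,0)$, the remainder $h:=\theta-\theta_\infty-\theta_s$ satisfies
\begin{equation}\label{h}
\rho(\pa_th+u\cdot\na h)-\Delta h=-c_v^{-1}(h+\theta_\infty)\rho\dv u,\qquad h(-1)\in L^2.
\end{equation}
The norms $\|\rho u\|_{L^3}$ and $\|u\cdot\na\rho\|_{L^{3/2}}$ are independent of $t$, and
are $O(N^{-1})$ by \eqref{small}. Sobolev's inequality thus gives, for large $N$,
$$c_v^{-1}\Bigl|\int h^2\rho\dv u\Bigr|
=c_v^{-1}\Bigl|\int\bigl(2h\,\rho u\cdot\na h+h^2u\cdot\na\rho\bigr)\Bigr|
\leq\frac14\|\na h\|_{L^2}^2.$$
As $\|\rho\dv u\|_{L^{6/5}}\leq K|t|^{1/4}$, multiplying \eqref{h} by $h$ yields
$\frac d{dt}\int\rho h^2+\|\na h\|_{L^2}^2\leq K$. Hence
\begin{equation}\label{hbound}
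h\in L^\infty(-1,0;L^2)\cap L^2(-1,0;H^1).
\end{equation}
Let $\psi$ be smooth, equal to $0$ near the origin and to $1$ outside a ball. For $t$ close
to $0$, $\pa_t(\psi h)=\psi\Delta h$ belongs to $L^2(H^{-1})$, so $\psi h$ has a limit in
$L^2$ as $t\to0$. Together with \eqref{hbound}, this shows that $h(t)$ tends to some
$h_0\in L^2$, in $L^1(B_1)$ and in $L^2(\R^3\setminus B_1)$. By Lemma \ref{l:Gamma},
$\theta_s\leq K|x|^{-2}$ and $\theta_s\to A|x|^{-2}$ for $x\neq0$. Therefore
\begin{equation}\label{trace}
\theta(t)-(\theta_\infty+A|x|^{-2}+h_0)\to0\quad\hbox{in }L^1(B_1)\hbox{ and in }L^2(\R^3\setminus B_1).
\end{equation}

\subsubsection*{Step 2: Pointwise bounds}
For $-1/2<t<0$, the function $(t',x')\mapsto h(|t|t',\sqrt{|t|}x')$ solves on
$[-2,-1]\times B_3$ a parabolic equation whose coefficients and source are smooth and
independent of $t$. By \eqref{hbound}, its $L^2$ norm is at most $K|t|^{-3/4}$. Interior
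estimates give $|h(t,x)|\leq K|t|^{-3/4}$ for $|x|\leq2\sqrt{|t|}$. As $\Gamma>0$, we get
\begin{equation}\label{core}
K^{-1}|t|^{-1}\leq\theta\leq K|t|^{-1}\quad\hbox{on }\cK,\hbox{ for $t$ close to }0.
\end{equation}
Outside $\cK$, $\theta$ solves the heat equation, and it tends to $\theta_\infty$ at
infinity. By the minimum principle, $\theta$ is bounded away from zero on
$(-\infty,0)\times\R^3$. The same holds for its trace at $t=0$.

\subsubsection*{Step 3: The potential}
The field $\pa_tu+u\cdot\na u+\rho^{-1}(\theta\na\rho-\cA u)$ is smooth for $t<0$, radial,
and vanishes outside $\cK$. It is thus the gradient of a smooth radial function $V_1$ that
vanishes outside $\cK$. The momentum equation holds with
$$V:=\theta-\theta_\infty+V_1.$$
For $t$ close to $0$, \eqref{core} gives $|\na V_1|\leq K|t|^{-3/2}$, so that
$\|\na V_1\|_{L^2}+\|\na\theta_s\|_{L^2}\leq K|t|^{-3/4}$. In view of \eqref{hbound},
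$\na\theta$ and $\na V$ belong to $L^1(-2,0;L^2)$. Since $V$ depends affinely on
$\theta_\infty$, the norm of $\na V$ in that space is bounded uniformly for
$\theta_\infty\in(0,1]$.

We now apply \eqref{scaling} with $r^2=\theta_\infty$, and keep the same notation. The
rescaled solution equals $(1,0,1)$ at time $-2r^2$. By \eqref{trace} and Step 2, its
temperature at $t=0$ is of the form \eqref{data}, with the same $A$. The norm of $\na V$
in $L^1_tL^2_x$ has been multiplied by $r^{1/2}$, so it is at most $\delta/2$ if $r$ is
small enough.

\subsubsection*{Step 4: Continuation after the singular time}
For $t>0$ we use the potential $V=e^{t\Delta}\theta_0-1$ and the solutions of Theorem
\ref{t:hot} with $k=4$. We reduce the final time so that $|\rho_\ell-1|\leq\delta$ and that
the contribution of positive times to $\|\na V\|_{L^1_tL^2_x}$ is at most $\delta/2$. Near
any point $(0,x)$ with $x\neq0$, $V$ solves the heat equation in the sense of
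distributions, hence is smooth.

As $t\to0^-$, we have $\|(\rho-1,u)\|_{L^2}\to0$, and
$$\|u\|_{L^3}\leq K,\qquad\|u\|_{L^\infty}+\|\na u\|_{L^2}^2\leq K|t|^{-1/2}.$$
The assumptions of Lemma \ref{l:glue} are therefore satisfied on both sides of $t=0$.
Translating time by $t_*:=2r^2$ completes the proof.\qed

\section{Appendix}

We first recall the classical local theory, see \cite{VH,MN}.

\begin{prop}\label{p:local}
Let $k\geq4$ and $\na V\in C^\infty([t_0,\infty);H^k)$. Assume that, at time $t_0$,
$(\rho-1,u,\theta-1)$ is in $H^k$ and $\rho$, $\theta$ are bounded away from zero. Then
\eqref{NSF} has a unique maximal solution with positive $\rho$, $\theta$ and
$$(\rho-1,u,\theta-1)\in C([t_0,T^*);H^k),\qquad(\na u,\na\theta)\in L^2_{loc}([t_0,T^*);H^k).$$
If $T^*<\infty$, then
$\|(\rho-1,u,\theta-1)\|_{H^k}+\|(1/\rho,1/\theta)\|_{L^\infty}$ is unbounded on $[t_0,T^*)$.
\end{prop}

It applies in Section \ref{s:hot} because $\bar\theta-1$ is in every $H^j$ for $t>0$. The
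next statement follows from \cite[Corollary IV.2.11 and Theorem V.3.1]{EN}.

\begin{prop}\label{p:semigroup}
Let $e^{\tau\cL}$ be a strongly continuous semigroup with growth bound $\omega>C_0$.
Assume that each $e^{\tau\cL}$ is the sum of a compact operator and of an operator of norm
at most $e^{C_0\tau}$. Then the spectrum of $\cL$ on the line $\re z=\omega$ is a nonempty
finite set of isolated eigenvalues. The associated spectral projector $\Pi$ has finite
rank, and $\|e^{\tau\cL}(\Id-\Pi)\|\leq Ke^{\omega'\tau}$ for some $\omega'<\omega$.
\end{prop}

Finally, we check that the balance laws have no defect at the singular time.

\begin{lem}\label{l:glue}
Let $I$ be a compact interval containing $0$, and let $\theta_0$ satisfy \eqref{data}. Let
$(\rho,u,\theta)$ be a classical solution on $I\setminus\{0\}$, with
$(\rho-1,u,\theta-1,\na V)\in L^\infty_{loc}(I\setminus\{0\};H^4)$. Assume that
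\begin{enumerate}
\item $\rho$, $1/\rho$ and $1/\theta$ are positive and bounded;
\item $u\in L^\infty(I;L^2\cap L^3)\cap L^1(I;L^\infty)$, $\na u\in L^2(I;L^2)$, and
$\na\theta,\na V\in L^1(I;L^2)$;
\item as $t\to0$, $(\rho-1,u)\to0$ in $L^2$, and $\theta-\theta_0\to0$ in $L^1(B_1)$ and in
$L^2(\R^3\setminus B_1)$.
\end{enumerate}
Then $(\rho,u,\theta)$, extended by $(1,0,\theta_0)$ at $t=0$, is a finite energy solution
on $I$.
\end{lem}
\begin{proof}
For $\theta$ bounded away from zero, $\log\theta$ is a Lipschitz function of $\theta$, and
the derivative of $\theta-1-\log\theta$ is bounded by $K\min(1,|\theta-1|)$. Since
$\theta_0-1$ is in $L^1(B_1)$ and in $L^2(\R^3\setminus B_1)$, assumption (3) implies that
$\theta-1-\log\theta$ converges in $L^1(\R^3)$ as $t\to0$. The density is bounded and tends
to $1$ in $L^2$. Hence $E$ is finite and continuous at $t=0$, and $\rho$, $\rho u$,
$\rho e$, $\rho s$ are continuous there with values in $L^1_{loc}$.

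The integrand of $E$ equals $\rho e-\rho s-(1+c_v)\rho+1$. So \eqref{energy} holds on
compact subintervals of $I\setminus\{0\}$, by \eqref{NSF} and \eqref{entropy}. As
$\rho u\cdot\na V\in L^1(I\times\R^3)$ and $\sigma\geq0$, we may let an endpoint tend to $0$.
This gives $\sigma\in L^1(I\times\R^3)$, hence $\na\log\theta\in L^2(I;L^2)$, as well as
\eqref{energy} on $I$.

All fluxes and sources are now locally integrable on $I\times\R^3$. For the terms
$\rho\theta u$ and $\rho su$, this is because $\theta\in L^\infty(I;L^1_{loc})$ and
$u\in L^1(I;L^\infty)$. It remains to test the equations on $\{|t|>t'\}$ and let $t'\to0$.
By the continuity of the four densities, the boundary terms at $t=\pm t'$ cancel in the
limit, or give the initial data if $0$ is the left endpoint of $I$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABC} D. Albritton, E. Bru\'e and M. Colombo, Non-uniqueness of Leray solutions
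of the forced Navier-Stokes equations, \emph{Ann. of Math.} 196 (2022), 415--455.
\bibitem{CFK} E. Chiodaroli, E. Feireisl and O. Kreml, On the weak solutions to the
equations of a compressible heat conducting gas, \emph{Ann. Inst. H. Poincar\'e Anal. Non
Lin\'eaire} 32 (2015), 225--243.
\bibitem{D} R. Danchin, Local theory in critical spaces for compressible viscous and
heat-conductive gases, \emph{Comm. Partial Differential Equations} 26 (2001), 1183--1233.
\bibitem{DH} R. Danchin and L. He, The Oberbeck-Boussinesq approximation in critical
spaces, \emph{Asymptot. Anal.} 84 (2013), 61--102.
\bibitem{EN} K.-J. Engel and R. Nagel, \emph{One-Parameter Semigroups for Linear
Evolution Equations}, Springer, 2000.
\bibitem{FN} E. Feireisl and A. Novotn\'y, \emph{Singular Limits in Thermodynamics of
Viscous Fluids}, Birkh\"auser, 2009.
\bibitem{FN2} E. Feireisl and A. Novotn\'y, Weak-strong uniqueness property for the full
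Navier-Stokes-Fourier system, \emph{Arch. Ration. Mech. Anal.} 204 (2012), 683--706.
\bibitem{GI} P. Germain and T. Iwabuchi, Forward self-similar solutions of the
compressible Navier-Stokes equations, \emph{Nonlinearity} 34 (2021).
\bibitem{GS} Y. Guo and W. Strauss, Instability of periodic BGK equilibria, \emph{Comm.
Pure Appl. Math.} 48 (1995), 861--894.
\bibitem{Hoff} D. Hoff, Discontinuous solutions of the Navier-Stokes equations for
multidimensional flows of heat-conducting fluids, \emph{Arch. Ration. Mech. Anal.} 139
(1997), 303--354.
\bibitem{HWY} T. Hou, Y. Wang and C. Yang, Nonuniqueness of Leray-Hopf solutions to the
unforced incompressible 3D Navier-Stokes equation, arXiv:2509.25116.
\bibitem{HL} X. Huang and J. Li, Global classical and weak solutions to the
three-dimensional full compressible Navier-Stokes system with vacuum and large
oscillations, \emph{Arch. Ration. Mech. Anal.} 227 (2018), 995--1059.
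\bibitem{JS} H. Jia and V. \v Sver\'ak, Are the incompressible 3d Navier-Stokes equations
locally ill-posed in the natural energy space?, \emph{J. Funct. Anal.} 268 (2015),
3734--3766.
\bibitem{Le} N. R. Lebovitz, On the necessity of Schwarzschild's criterion for stability,
\emph{Astrophys. J.} 146 (1966), 946--949.
\bibitem{LQZZ} Y. Li, P. Qu, Z. Zeng and D. Zhang, Non-uniqueness for the hypo-viscous
compressible Navier-Stokes equations, arXiv:2212.05844.
\bibitem{MN} A. Matsumura and T. Nishida, The initial value problem for the equations of
motion of viscous and heat-conductive gases, \emph{J. Math. Kyoto Univ.} 20 (1980),
67--104.
\bibitem{Nash} J. Nash, Le probl\`eme de Cauchy pour les \'equations diff\'erentielles d'un
fluide g\'en\'eral, \emph{Bull. Soc. Math. France} 90 (1962), 487--497.
\bibitem{Vi} M. Vishik, Instability and non-uniqueness in the Cauchy problem for the
Euler equations of an ideal incompressible fluid, Parts I and II, arXiv:1805.09426 and
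arXiv:1805.09440.
\bibitem{VH} A. I. Vol'pert and S. I. Hudjaev, On the Cauchy problem for composite
systems of nonlinear differential equations, \emph{Math. USSR Sb.} 16 (1972), 517--544.
\bibitem{P1} \emph{On the sharp $L^2$ threshold and non-uniqueness in subcritical Besov
spaces for the 1-D compressible Navier-Stokes equations}, preprint, arXiv:2612.13007.
\bibitem{P2} \emph{Non-uniqueness from the rest state for the compressible Navier-Stokes
equations with classical viscosity}, preprint, arXiv:2612.10536.
\end{thebibliography}

\end{document}
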